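\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\un}{\mathfrak{u}(n)}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\mb}{{\bar\mu}}

\title[Global regularity for space-time monopoles]{Global regularity for space-time monopoles and Ward's chiral model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
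\maketitle

\begin{abstract}
The space-time monopole equation and Ward's integrable chiral model are energy-critical wave equations in $2+1$ dimensions. The main result states that for compact structure groups every smooth initial datum has a global smooth solution, with no assumption on size, decay or spectrum. For monopoles this holds on every globally hyperbolic Einstein--Weyl space. In Minkowski space we determine exactly which Lie algebras allow blow-up, and we prove polynomial growth bounds and global well-posedness in $H^1$.

The proof regards the Cauchy data as a holomorphic vector bundle on a transport twistor space and recovers the solution by a loop group factorisation along holomorphic disks. The estimates come from a nonlinear version of Poisson's formula.
\end{abstract}

\section{Introduction}

For geometric wave equations in two space dimensions the conserved energy is scale invariant, and a smooth solution may break down by concentrating a soliton at a point. Wave maps into spheres are known to do so \cite{KST,RS}. Ward's chiral model has the same energy, the same scaling and the same static solutions as the wave map equation, but it is integrable. The aim of this paper is to show that its solutions never break down, and to prove the same for the space-time monopole equation, of which the model is a gauge-fixed form. The argument rests on an idea that Bohr and Paternain \cite{BP} developed for X-ray tomography: a connection and a Higgs field on a surface can be viewed as a holomorphic vector bundle on a degenerate complex surface.

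Let us fix the setting. On Minkowski space $\R^{1+2}$ we use coordinates $(t,x_1,x_2)$, with $\partial_0=\partial_t$. Let $\g$ be a finite dimensional real Lie algebra, $A$ a $\g$-valued $1$-form and $\Phi$ a $\g$-valued function. Put $F_{jk}=\partial_jA_k-\partial_kA_j+[A_j,A_k]$ and $D_j\Phi=\partial_j\Phi+[A_j,\Phi]$. The \emph{space-time monopole equation} \cite{W89,DTU} is
\begin{equation}\label{mono}
F_{12}=D_0\Phi,\qquad F_{02}=D_1\Phi,\qquad F_{01}=-D_2\Phi .
\end{equation}
Its Cauchy data $(A_1^\circ,A_2^\circ,\Phi^\circ)=(A_1,A_2,\Phi)|_{t=0}$ obey no constraint, and a gauge transformation always achieves $A_0=0$. \emph{Ward's model} \cite{W88}, for a map $J$ into a closed subgroup $G\subset U(n)$, is
\begin{equation}\label{ward}
(\partial_t+\partial_1)\big(J^{-1}(\partial_t-\partial_1)J\big)=\partial_2\big(J^{-1}\partial_2J\big).
\end{equation}
It differs from the wave map equation only by the term $[J^{-1}\partial_tJ,J^{-1}\partial_1J]$. The quantities $P=J^{-1}(\partial_t-\partial_1)J$ and $Q=J^{-1}\partial_2J$ satisfy
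\begin{equation}\label{PQ}
(\partial_t+\partial_1)P=\partial_2Q,\qquad (\partial_t-\partial_1)Q=\partial_2P-[P,Q].
\end{equation}
This is \eqref{mono} in the gauge
\begin{equation}\label{wardgauge}
A_0=-A_1=P/2,\qquad A_2=\Phi=Q/2 .
\end{equation}
The $L^2$-norm of $(P,Q)$ is conserved and scale invariant.

The Cauchy problem has been approached from two sides. Inverse scattering gives global solutions for small, rapidly decaying data, by work of Villarroel \cite{Vil}, Fokas and Ioannidou \cite{FI} and Dai, Terng and Uhlenbeck \cite{DTU}. In \cite{DTU} solitons are added to these solutions by B\"acklund transformations. Wu \cite{Wu1,Wu2} removed the smallness condition for decaying data, at the price of hypotheses on the poles of the associated eigenfunctions. Dispersive methods give local well-posedness of \eqref{mono} in $H^s$ for $s>1/4$, due to Czubak \cite{Cz} for small data and to Bournaveas and Candy \cite{BC} for large data. To our knowledge it has remained open whether an arbitrary smooth solution, even a compactly supported one, exists for all time.

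\subsection{Global regularity}
Our first result answers this question for every Lie algebra.

\begin{theorem}\label{mainmono}
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item For all smooth $\g$-valued Cauchy data on $\R^2$, equation \eqref{mono} has a smooth solution on $\R^{1+2}$ with $A_0=0$.
\item $\g$ has no subalgebra isomorphic to $\mathfrak{sl}(2,\R)$.
\end{enumerate}
The solution in (i) is unique. In particular, global regularity holds for every compact structure group.
\end{theorem}

\begin{theorem}\label{mainward}
Let $G\subset U(n)$ be a closed subgroup. For all smooth data $(J,\partial_tJ)|_{t=0}\colon\R^2\to TG$, Ward's equation \eqref{ward} has a unique smooth solution $J\colon\R^{1+2}\to G$.
\end{theorem}

\subsection{Twistor correspondence}
The monopole equation is defined, and has a Lax pair, on any Lorentzian Einstein--Weyl $3$-manifold (see \S\ref{prelim}). Examples include all space-times of constant curvature and the deformations of de Sitter space constructed in \cite{LM}. By a \emph{Cauchy surface} we mean a smooth spacelike surface that every inextendible causal curve meets exactly once. The two theorems above will be deduced from the following one.

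\begin{theorem}\label{mainEW}
Let $M$ be an oriented and time-oriented Lorentzian Einstein--Weyl $3$-manifold with Cauchy surface $\Sigma$. Let $E^\circ\to\Sigma$ be a Hermitian vector bundle with a smooth unitary connection $A^\circ$ and a smooth skew-Hermitian endomorphism field $\Phi^\circ$. Then there is a smooth monopole $(E,A,\Phi)$ on all of $M$ that restricts to $(E^\circ,A^\circ,\Phi^\circ)$. It is unique up to an isomorphism which is the identity over $\Sigma$.
\end{theorem}

Here is the idea of the proof. Following \cite{BP}, the data define a holomorphic vector bundle on a disk bundle $Z\to\Sigma$, whose complex structure degenerates to a transport equation on the boundary. The causal geodesics through a point of $M$ cut out a holomorphic disk in $Z$. Along this disk the bundle has a holomorphic frame that is unitary on the boundary circle, and these frames determine the solution. A singularity could only arise where the frame fails to exist. For the unitary group this never happens.

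\subsection{A nonlinear Poisson formula}
In Minkowski space the disk belonging to $(t,x)$ lies over the base $\{|\zeta-x|\le t\}$ of the backward light cone. If $\Psi$ denotes the frame just described, then for $t>0$
\begin{equation}\label{poissonintro}
\Phi(t,x)=\frac1{2\pi t}\int_{|\zeta-x|<t}\frac{\big[\Psi^{-1}\big(\Phi^\circ+tF_{12}^\circ+D^\circ_{\zeta-x}\Phi^\circ\big)\Psi\big]_{\rm sk}}{\sqrt{t^2-|\zeta-x|^2}}\,d\zeta ,
\end{equation}
where $[\,\cdot\,]_{\rm sk}$ is the skew-Hermitian part. For $n=1$ this is Poisson's formula for the wave equation. In general the whole nonlinearity sits in $\Psi$, which we bound by the maximum principle. Write $|\cdot|$ for the operator norm and put
\begin{equation}\label{kappa}
\kappa=|F_{12}^\circ|+\sup_{|y|\le1}|D^\circ_y\Phi^\circ| .
\end{equation}

\begin{theorem}[Growth]\label{maingrowth}
Consider smooth $\un$-valued data with $\Phi^\circ\in L^2\cap L^\infty$ and $\kappa\in L^1\cap L^\infty$, and let $m=\|\kappa\|_{L^1}$.
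\begin{enumerate}[label=(\roman*)]
\item We have $\|\Phi(t)\|_{L^\infty}\le C(1+|t|)^{m/\pi+1}$. For compactly supported data the exponent improves to $m/\pi-1/2$.
\item If the data and all their derivatives are bounded, then in a suitable gauge each derivative of $(A,\Phi)$ is bounded by a polynomial in $|t|$, uniformly in $x$.
\end{enumerate}
\end{theorem}

Some growth is to be expected, as there are explicit solutions whose lumps keep sharpening as $t\to\infty$ \cite{W95}. Formula \eqref{poissonintro} also reaches data of finite regularity.

\begin{theorem}[Global well-posedness]\label{mainH1}
Let $\g\subset\un$ be a subalgebra. For all data in $H^1(\R^2,\g\oplus\g)$, system \eqref{PQ} has a unique solution in $C(\R,H^1)$. For each $T>0$ the solution map $H^1\to C([-T,T],H^1)$ is continuous and bounded on bounded sets.
\end{theorem}

We do not obtain global well-posedness below $H^1$, in particular not in the critical space $L^2$.

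\section{Preliminaries}\label{prelim}

Let $(M,g)$ be an oriented and time-oriented Lorentzian $3$-manifold. A \emph{frame} is a positive orthonormal frame $e_0,e_1,e_2$ with $e_0$ future pointing. The cross product, defined by $g(u\times w,\cdot)=-\mathrm{vol}(u,w,\cdot)$, satisfies
\[
e_1\times e_2=e_0,\qquad e_2\times e_0=-e_1,\qquad e_0\times e_1=-e_2 .
\]
A \emph{Weyl connection} is a torsion-free connection $\nabla$ with $\nabla g=-2\omega\otimes g$ for a $1$-form $\omega$. It is \emph{Einstein--Weyl} if its symmetrised Ricci tensor is pointwise a multiple of $g$, and we assume this from now on.

A \emph{pair} $(A,\Phi)$ on a Hermitian bundle $E\to M$ consists of a unitary connection and a skew-Hermitian endomorphism field. With $D\Phi=d_A\Phi-\omega\Phi$, it is a \emph{monopole} if
\begin{equation}\label{monoEW}
F_A(u,w)=D\Phi(u\times w)\qquad\text{for all tangent vectors }u,w .
\end{equation}
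In Minkowski space, with $\omega=0$, this is \eqref{mono}.

\subsection{Null planes}
The complex $2$-planes in $T_\C M$ on which $g$ is degenerate form a $\C P^1$-bundle over $M$. In a frame they are the planes $\Pi_\mu$ spanned by
\begin{equation}\label{Ls}
L_1=e_0+\mu(e_1-ie_2),\qquad L_2=\mu e_0+e_1+ie_2,
\end{equation}
together with their limit as $\mu\to\infty$. The plane $\Pi_\mu$ is real exactly when $|\mu|=1$, and then $\bar L_1=\mb L_2$. Define a linear form $\phi$ on $\Pi_\mu$ by $\phi(L_1)=i$ and $\phi(L_2)=-i\mu$. A direct computation gives
\begin{equation}\label{phi}
u\times w=\phi(u)w-\phi(w)u,\qquad g(u,w)=\phi(u)\phi(w)\qquad(u,w\in\Pi_\mu).
\end{equation}
The first identity shows that $\phi$ is independent of the frame, and real on real planes.

Let $\DD=\{|\mu|\le1\}$. A change of frame acts on $\mu$ by an automorphism of $\DD$, and so does parallel transport. Hence the planes with $\mu\in\DD$ form a disk bundle $p\colon N\to M$, and the horizontal lifts defined by $\nabla$ are tangent to $\partial N=\{|\mu|=1\}$. We use two distributions:
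\begin{itemize}
\item $\D\subset T_\C N$ is spanned by $\partial_\mb$ and the horizontal lift of $\Pi_\mu$;
\item $\RR\subset T\partial N$ is the horizontal lift of the real null planes.
\end{itemize}
Modulo $\partial_\mb$, the horizontal lift of $L_j$ is $\hat L_j=L_j+\ell_j\partial_\mu$, where $\ell_j$ is a polynomial in $\mu$. Thus $\hat L_1,\hat L_2,\partial_\mb$ span $\D$, and $[\partial_\mb,\hat L_j]=0$. We regard $\phi$ and $\omega$ as linear forms on $\D$ by composing with $p_*$.

A theorem of Cartan \cite{Car} (see also \cite{LM}) states that a Weyl connection is Einstein--Weyl if and only if $\RR$ is integrable.

\begin{lemma}\label{involutive}
The distribution $\D$ is involutive, and $d\phi=-\omega\wedge\phi$ on $\D$.
\end{lemma}

\begin{proof}
The expression $[\hat L_1,\hat L_2]\wedge\hat L_1\wedge\hat L_2$ is polynomial in $\mu$. By Cartan's theorem it vanishes for $|\mu|=1$, hence everywhere. So $[\hat L_1,\hat L_2]$ is a combination of $\hat L_1$ and $\hat L_2$, with coefficients holomorphic in $\mu$.

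Both sides of the claimed identity vanish on $(\partial_\mb,\hat L_j)$, and on $(\hat L_1,\hat L_2)$ both are holomorphic in $\mu$. It therefore suffices to check it on the leaves of $\RR$. A leaf projects to an immersed surface whose tangent planes are parallel along it, so $\nabla$ restricts to a torsion-free connection on this surface. There $g=\phi\otimes\phi$ by \eqref{phi}, and $\nabla g=-2\omega\otimes g$ gives $\nabla\phi=-\omega\otimes\phi$. Antisymmetrising completes the proof.
\end{proof}

\subsection{Factorisation theorems}
We use two classical facts.
\begin{enumerate}[label=(\alph*)]
\item \emph{The Oka--Grauert principle on the disk} (\cite[Appendix]{BP}, after \cite{Mal}). If $b\in C^\infty(\DD,\C^{n\times n})$ depends smoothly on parameters, then $\partial_\mb R+bR=0$ has a solution $R\in C^\infty(\DD,GL(n,\C))$ that depends smoothly on them.
\item \emph{Loop group factorisation} \cite[Theorem 8.1.1]{PS}. Every smooth loop $\gamma\colon\partial\DD\to GL(n,\C)$ is uniquely a product $\gamma_u\gamma_+$, where $\gamma_u$ is unitary, $\gamma_u(1)=\Id$, and $\gamma_+$ extends to a holomorphic map from $\DD$ to $GL(n,\C)$. The factors depend smoothly on $\gamma$.
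\end{enumerate}
Together they give the following lemma, which is the one-dimensional case of Donaldson's Dirichlet problem \cite{Don}.

\begin{lemma}\label{disk}
Let $O\subset\R^d$ be open and $b\in C^\infty(O\times\DD,\C^{n\times n})$. Then there is $\Psi\in C^\infty(O\times\DD,GL(n,\C))$ with
\begin{equation}\label{diskproblem}
\partial_\mb\Psi+b\Psi=0,\qquad \Psi\in U(n)\ \text{ for }|\mu|=1 .
\end{equation}
At each point of $O$ the solution is unique up to right multiplication by a constant unitary matrix.
\end{lemma}

\begin{proof}
Take $R$ from (a), factor $R|_{\partial\DD}=\gamma_u\gamma_+$ by (b), and set $\Psi=R\gamma_+^{-1}$. If $\Psi'$ is another solution, then $\Theta=\Psi^{-1}\Psi'$ is holomorphic and unitary on $\partial\DD$. The maximum principle gives $|\Theta^{\pm1}|\le1$, so $\Theta^*\Theta=\Id$ on $\DD$. Applying $\partial_\mu$ shows that $\Theta$ is constant.
\end{proof}

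\section{Twistor correspondence}\label{twistor}

A \emph{partial connection} $\dd$ along $\D$ on a complex vector bundle differentiates sections in the directions of $\D$ only. It is \emph{flat} if $[\dd_W,\dd_{W'}]=\dd_{[W,W']}$ for all sections $W,W'$ of $\D$.

\begin{definition}\label{twb}
A \emph{twistor bundle} on $N$ is a complex vector bundle with a flat partial connection along $\D$, together with a Hermitian metric over $\partial N$ that is parallel along $\RR$. Isomorphisms are required to preserve both structures.
\end{definition}

\subsection{Monopoles as twistor bundles}
A pair $(A,\Phi)$ on $E$ defines on $p^*E$ the partial connection
\begin{equation}\label{lax}
\dd=p^*A+\phi\,\Phi .
\end{equation}
The metric is parallel along $\RR$, because $\phi$ is real there. In a frame of $M$ and a unitary frame of $E$, the coefficient of $\dd$ along $\partial_\mb$ is zero, and those along $\hat L_1,\hat L_2$ are
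\begin{equation}\label{Bs}
B_1=A_0+i\Phi+\mu(A_1-iA_2),\qquad B_2=\mu(A_0-i\Phi)+A_1+iA_2 .
\end{equation}
In particular $\dd$ determines $(A,\Phi)$.

\begin{proposition}[Twistor correspondence A]\label{tcA}
The partial connection \eqref{lax} is flat if and only if $(A,\Phi)$ is a monopole. Every twistor bundle on $N$ is isomorphic to one of this form, and every isomorphism between two such bundles is the pull-back of a unitary isomorphism of the monopoles.
\end{proposition}

\begin{proof}
Let $W,W'\in\D$ project to $u,w\in\Pi_\mu$. By Lemma \ref{involutive} and \eqref{phi}, the curvature of \eqref{lax} on $(W,W')$ is
\[
F_A(u,w)+D\Phi(u)\phi(w)-D\Phi(w)\phi(u)=F_A(u,w)-D\Phi(u\times w).
\]
As $\mu$ varies, $L_1\wedge L_2$ spans $\Lambda^2T_\C M$. This proves the first claim.

Now let $V$ be a twistor bundle. Over a small ball $O\subset M$, choose a trivialisation of $V|_{O\times\DD}$ that is unitary over $\partial N$. In it $\dd_{\partial_\mb}=\partial_\mb+b$. Lemma \ref{disk} provides a smooth frame of $V|_{O\times\DD}$ that is holomorphic on each fibre of $p$ and unitary over $\partial N$. Any two such frames differ by a smooth map $O\to U(n)$. These maps are the transition functions of a Hermitian bundle $E\to M$ with $V=p^*E$.

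In one of these frames, $\dd_{\partial_\mb}=\partial_\mb$ and $\dd_{\hat L_j}=\hat L_j+B_j$. Flatness gives $\partial_\mb B_j=0$. The metric is parallel along $\RR$ and $\bar L_1=\mb L_2$ on $\partial N$, so
\[
B_2=-\mu B_1^*\qquad\text{for }|\mu|=1 .
\]
Neither $B_1$ nor $B_2$ has negative Fourier modes. Hence $B_1=\beta_0+\mu\beta_1$ and $B_2=-\mu\beta_0^*-\beta_1^*$, with $\beta_0,\beta_1$ smooth on $O$. Write $\beta_0=A_0+i\Phi$ and $\beta_1=A_1-iA_2$ with skew-Hermitian $A_0,A_1,A_2,\Phi$. Then \eqref{Bs} holds. Since $\dd$ determines the pair, these local pairs fit together to a pair on $E$, and it is a monopole by the first claim.

Finally, an isomorphism $p^*E\to p^*E'$ of twistor bundles is holomorphic on each fibre of $p$ and unitary on its boundary. By Lemma \ref{disk} it is constant on the fibres. So it comes from a unitary isomorphism $E\to E'$, which intertwines the pairs.
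\end{proof}

\subsection{Cauchy data and the transport twistor space}
Let $\Sigma$ be a Cauchy surface and put
\[
Z=N|_\Sigma,\qquad \D_Z=\D\cap T_\C Z,\qquad \RR_Z=\RR\cap TZ .
\]
In a frame with $e_1,e_2$ tangent to $\Sigma$, the distribution $\D_Z$ is spanned by the commuting vector fields $\partial_\mb$ and $\hat L_2-\mu\hat L_1$. The line field $\RR_Z$ defines a transport equation on the circle bundle $\partial Z$. Twistor bundles on $Z$ are defined as in Definition \ref{twb}, using $\D_Z$ and $\RR_Z$.

Cauchy data $(E^\circ,A^\circ,\Phi^\circ)$ define a partial connection $p^*A^\circ+\phi\,\Phi^\circ$ along $\D_Z$. Its coefficient along $\hat L_2-\mu\hat L_1$ is
\begin{equation}\label{a}
a=(A_1^\circ+iA_2^\circ)-2i\mu\Phi^\circ-\mu^2(A_1^\circ-iA_2^\circ).
\end{equation}
Since $a$ is holomorphic in $\mu$, this partial connection is flat. Thus \emph{all} Cauchy data define a twistor bundle $V^\circ$ on $Z$.

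\begin{proposition}[Twistor correspondence B]\label{tcB}
There is a smooth retraction $\pi\colon N\to Z$ such that the pull-back of a twistor bundle on $Z$ is a twistor bundle on $N$. Every twistor bundle $V$ on $N$ is isomorphic to $\pi^*(V|_Z)$ by an isomorphism that is the identity over $Z$.
\end{proposition}

\begin{proof}
The vector
\begin{equation}\label{T}
L_1+\mb L_2=(1+|\mu|^2)e_0+2(\operatorname{Re}\mu)\,e_1+2(\operatorname{Im}\mu)\,e_2
\end{equation}
is real, causal and future pointing. For $|\mu|<1$ it spans the real vectors in $\Pi_\mu$. Its direction is therefore independent of the frame, and by continuity this persists on $\partial N$. Normalise it to have unit length in a complete Riemannian metric on $M$, and let $T$ be its horizontal lift. Then $T$ is a smooth real section of $\D$, and along $\partial N$ it lies in $\RR$.

The map $p$ is proper and $T$ is tangent to $\partial N$, so the flow of $T$ is complete. Its orbits project to causal curves of infinite Riemannian length in both directions. Such curves are inextendible. Each orbit thus meets $Z$ exactly once, and it does so transversally because $\Sigma$ is spacelike. Hence the flow gives a diffeomorphism $\R_s\times Z\cong N$ with $T=\partial_s$. Let $\pi$ be the projection to $Z$.

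Since $\D$ and $\RR$ are involutive and contain $T$, they are preserved by its flow. In the product decomposition this means
\[
\D=\C\partial_s\oplus\D_Z,\qquad \RR=\R\partial_s\oplus\RR_Z .
\]
It follows that the pull-back of a twistor bundle, with $\dd_T=\partial_s$ and with the pulled back metric, is a twistor bundle.

Conversely, parallel transport along $T$ identifies a twistor bundle $V$ with $\pi^*(V|_Z)$. This is an isometry over $\partial N$, because $T\in\RR$ there. Under the identification $\dd_T=\partial_s$, and flatness says that $\dd_W$ is independent of $s$ for each section $W$ of $\D_Z$. So the partial connections agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainEW}]
By Propositions \ref{tcA} and \ref{tcB}, the bundle $\pi^*V^\circ$ comes from a smooth monopole $(E,A,\Phi)$ on $M$. Over $\Sigma$ the map $\pi$ is the identity, so unitary frames of $E^\circ$ are holomorphic on the fibres of $p$ and unitary on their boundaries. Hence $E|_\Sigma=E^\circ$. Comparing $B_2-\mu B_1$ in \eqref{Bs} with \eqref{a} shows that the monopole has the prescribed Cauchy data.

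If another monopole has these data, then its twistor bundle restricts to $V^\circ$. By Proposition \ref{tcB} it is isomorphic to $\pi^*V^\circ$, and Proposition \ref{tcA} gives the required isomorphism of monopoles.
\end{proof}

\subsection{Coordinates and Minkowski case}\label{coordinates}
Let $M=\R^{1+2}$, $\Sigma=\{t=0\}$ and $E^\circ=\Sigma\times\C^n$. Identify $x$ with $z=x_1+ix_2$. Then $N=\R^{1+2}\times\DD$ and
\[
L_1=\partial_t+2\mu\partial_z,\qquad L_2=\mu\partial_t+2\partial_{\bar z},\qquad \Xi:=L_2-\mu L_1=2(\partial_{\bar z}-\mu^2\partial_z).
\]
After rotating $\mu$ by a right angle, $(Z,\D_Z)$ is the transport twistor space of the Euclidean plane from \cite[\S4.2]{BP}, and $V^\circ$ is the bundle attached there to the pair $(A^\circ,\Phi^\circ)$. By \eqref{T}, the retraction is
\[
\pi(t,x,\mu)=(\zeta,\mu),\qquad \zeta=x-ty,\qquad y=\frac{2\mu}{1+|\mu|^2}.
\]
Differentiating,
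\[
\pi_*L_1=-\frac{\mb\,\Xi}{1+|\mu|^2},\qquad \pi_*L_2=\frac{\Xi}{1+|\mu|^2},\qquad \pi_*\partial_\mb=\partial_\mb-\frac{t\,\Xi}{(1+|\mu|^2)^2}.
\]
So the solution is obtained by solving \eqref{diskproblem} with
\begin{equation}\label{b}
b(t,x,\mu)=-\frac{t\,a(\zeta,\mu)}{(1+|\mu|^2)^2},
\end{equation}
normalised by $\Psi(t,x,1)=\Id$. Evaluating \eqref{Bs} at $\mu=0$, we find it in the form
\begin{equation}\label{solution}
A_0+i\Phi=\Psi^{-1}\partial_t\Psi\big|_{\mu=0},\qquad A_1+iA_2=\Psi^{-1}\big(2\partial_{\bar z}\Psi+a\Psi\big)\big|_{\mu=0}.
\end{equation}

\begin{remark}\label{tog}
The Transport Oka--Grauert principle linearises this evolution. Applied to the disk $|x|\le r$, it gives a smooth solution $R$ of $(\Xi+a)R=0$ that is invertible and holomorphic in $\mu\in\DD$ \cite[Theorem 1.3]{BP}. For $|\mu|=1$ the matrix $R^*R$ is constant along the lines orthogonal to $\mu$, so $R^*R=H(x\cdot\mu,\mu)$ for a positive definite function $H$. Over the diamond $|t|+|x|<r$, the frame $R\circ\pi$ of $\pi^*V^\circ$ is parallel, and in it the boundary metric is $H(x\cdot\mu-t,\mu)$. Thus $\Psi=(R\circ\pi)\gamma_+^{-1}$, where $H(x\cdot\mu-t,\mu)=\gamma_+^*\gamma_+$ is a Birkhoff factorisation. In other words, the monopole flow translates $H$, and on a bounded diamond no discrete scattering data are needed.
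\end{remark}

\subsection{Discussion of related work}
The description of monopoles by holomorphic bundles goes back to Ward \cite{W89}. That a positive definite metric on the real locus excludes singularities is the mechanism behind Mason's global anti-self-dual Yang--Mills fields in split signature \cite{Mas}, and it also underlies the range characterisations in \cite{BP}. The disk bundle $N$ and its foliation by Weyl geodesics are used by LeBrun and Mason \cite{LM} to study the background geometry. The step taken here is to use the degenerate surface $Z$ of \cite{BP}, with its bundles smooth up to the boundary, as the carrier of arbitrary Cauchy data.

Inverse scattering instead seeks frames of $V^\circ$ that are normalised at spatial infinity. These can have poles in $\mu$, which is the source of the hypotheses in \cite{DTU,Wu1,Wu2}. Problem \eqref{diskproblem} involves only a compact part of the data and is always solvable.

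\section{Global regularity in Minkowski space}\label{regularity}

For $A_0=0$, equation \eqref{mono} reads
\begin{equation}\label{temporal}
\begin{gathered}
\partial_tA_1=-\partial_2\Phi-[A_2,\Phi],\qquad \partial_tA_2=\partial_1\Phi+[A_1,\Phi],\\
\partial_t\Phi=\partial_1A_2-\partial_2A_1+[A_1,A_2].
\end{gathered}
\end{equation}
Both \eqref{temporal} and \eqref{PQ} are symmetric hyperbolic, with constant principal part and propagation speed at most one. A linear system with such a principal part, and with smooth coefficients and source, has a unique global smooth solution for all smooth data. The local energy estimate also shows that a smooth solution of \eqref{temporal} or \eqref{PQ} is determined in each backward light cone by the data on its base. This gives the uniqueness statement in Theorem \ref{mainmono}.

\begin{proof}[Proof of Theorem \ref{mainmono}]
Suppose that (ii) fails. Then $\g$ contains nonzero elements with $[T_1,T_2]=T_3$, $[T_2,T_3]=-T_1$ and $[T_3,T_1]=-T_2$. The triple $(T_1,T_2,T_3)/(1-t)$ solves \eqref{temporal} for $t<1$. Any solution whose data equal $(T_1,T_2,T_3)$ on the unit disk agrees with it on the cone $|x|<1-t$, $t\ge0$, and is unbounded near the tip. So (i) fails, even for compactly supported data.

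For the converse, first let $\g\subset\un$. Theorem \ref{mainEW} gives a global monopole. Trivialising $E$ by parallel transport along the $t$-lines, we get a $\un$-valued solution $u=(A_1,A_2,\Phi)$ of \eqref{temporal}. Split $u=u'+u''$ according to $\un=\g\oplus\g^\perp$. Brackets of components of $u'$ lie in $\g$, so $u''$ solves a homogeneous linear system with smooth coefficients and zero data. Hence $u''=0$.

Now assume (ii) and argue by induction on $\dim\g$. If $\g$ is semisimple, then it is compact, because a non-compact real semisimple Lie algebra contains $\mathfrak{sl}(2,\R)$. So it embeds into some $\un$, and we are done.

Otherwise $\g$ has a nonzero abelian ideal $\mathfrak a$. By Levi's theorem a copy of $\mathfrak{sl}(2,\R)$ in $\g/\mathfrak a$ would lift to $\g$, so $\g/\mathfrak a$ satisfies (ii). Solve the projected problem globally, and lift the solution to a $\g$-valued function $u'$ by a linear section. Since $[\mathfrak a,\mathfrak a]=0$, the condition that $u'+u''$ solve \eqref{temporal} with the given data is a linear inhomogeneous Cauchy problem for the $\mathfrak a$-valued function $u''$. It has a global smooth solution.
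\end{proof}

\begin{lemma}\label{PQglobal}
Let $\g\subset\un$. For all smooth $\g$-valued data $(P^\circ,Q^\circ)$, system \eqref{PQ} has a unique smooth solution on $\R^{1+2}$.
\end{lemma}

\begin{proof}
Let $(A,\Phi)$ be the global solution with $A_1^\circ=-P^\circ/2$ and $A_2^\circ=\Phi^\circ=Q^\circ/2$. By \eqref{mono}, the operators
\[
\mathcal Y=\partial_t+\partial_1+A_0+A_1\quad\text{and}\quad \mathcal X=\partial_2+A_2-\Phi
\]
commute. Solve $\mathcal Yk=0$ with $k|_{t=0}=\Id$. Then $k$ takes values in the connected group with Lie algebra $\g$. The function $\mathcal Xk$ is annihilated by $\mathcal Y$ and vanishes at $t=0$, so it is zero. The gauge transformation $k$ therefore brings $(A,\Phi)$ into the form \eqref{wardgauge} without changing the Cauchy data. In that gauge \eqref{mono} is \eqref{PQ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainward}]
The data for $J$ determine $P^\circ$ and $Q^\circ$. Let $(P,Q)$ be the solution from Lemma \ref{PQglobal}, and solve $(\partial_t-\partial_1)J=JP$ with the given initial value of $J$. By the second equation in \eqref{PQ}, the function $W=\partial_2J-JQ$ satisfies $(\partial_t-\partial_1)W=WP$. It vanishes at $t=0$, hence everywhere. The first equation in \eqref{PQ} is now \eqref{ward}, and $\partial_tJ$ has the prescribed initial value. Uniqueness of $J$ follows from that of $(P,Q)$.
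\end{proof}

\section{Estimates}\label{estimates}

We keep the notation of \S\ref{coordinates}, with $t\ne0$, and evaluate the Cauchy data at $\zeta$. Put
\[
c=\frac{1-|\mu|^2}{1+|\mu|^2}=\sqrt{1-|y|^2},\qquad \mathcal J=\frac{4t^2c}{(1+|\mu|^2)^2}.
\]
The map $\mu\mapsto\zeta$ is a bijection from $\DD$ onto $\{|\zeta-x|\le|t|\}$, with Jacobian $\mathcal J$ and Lipschitz constant $2|t|$. We record the identities
\begin{equation}\label{identities}
c_\mb=\frac{-2\mu}{(1+|\mu|^2)^2},\qquad c_{\mu\mb}=-\frac{\mathcal J}{2t^2},\qquad (\mu\partial_\mu+\mb\partial_\mb)\zeta=-tcy .
\end{equation}
For fixed $x$, let $\nabla^\circ$ be the pull-back of $d+A^\circ$ under $(t,\mu)\mapsto\zeta$. By \eqref{a} and \eqref{b},
\begin{equation}\label{dbar}
\partial_\mb+b=\nabla^\circ_\mb-itc_\mb\Phi^\circ .
\end{equation}

\subsection{The Poisson formula}
For $t>0$ let
\[
U(t)f(x)=\frac1{2\pi}\int_{|\zeta-x|<t}\frac{f(\zeta)\,d\zeta}{\sqrt{t^2-|\zeta-x|^2}}
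\]
be the solution of the linear wave equation with data $(0,f)$.

\begin{proposition}\label{poisson}
For smooth $\un$-valued data, the solution \eqref{solution} satisfies
\begin{equation}\label{poissonmu}
\Phi(t,x)=\frac2\pi\int_\DD\Big[\Psi^{-1}\big(\Phi^\circ+tF^\circ_{12}-tD^\circ_y\Phi^\circ\big)\Psi\Big]_{\rm sk}\frac{d^2\mu}{(1+|\mu|^2)^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $w=\Psi^{-1}\nabla^\circ_t\Psi$. It is skew-Hermitian on $\partial\DD$. Since $\partial_t\zeta=-y$ vanishes at $\mu=0$, we have $w(0)=A_0+i\Phi$ by \eqref{solution}. Conjugation by $\Psi$ turns $\partial_\mb+b$ into $\partial_\mb$ and $\nabla_t^\circ$ into $\partial_t+w$. Hence
\[
\partial_\mb w=\Psi^{-1}[\partial_\mb+b,\nabla_t^\circ]\Psi .
\]
The vectors
\[
\partial_\mb\zeta=-\frac{2t(\partial_{\bar z}-\mu^2\partial_z)}{(1+|\mu|^2)^2},\qquad \partial_t\zeta=-\frac{2(\mu\partial_z+\mb\partial_{\bar z})}{1+|\mu|^2},
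\]
together with $F_{A^\circ}(\partial_z,\partial_{\bar z})=\frac i2F_{12}^\circ$, give $[\nabla^\circ_\mb,\nabla^\circ_t]=itc_\mb F_{12}^\circ$. With \eqref{dbar} this yields
\[
[\partial_\mb+b,\nabla_t^\circ]=ic_\mb\big(\Phi^\circ+tF_{12}^\circ-tD_y^\circ\Phi^\circ\big).
\]
Insert this into the Cauchy--Pompeiu formula
\[
w(0)=\frac1{2\pi}\int_0^{2\pi}w(e^{i\theta})\,d\theta-\frac1\pi\int_\DD\frac{\partial_\mb w}{\mu}\,d^2\mu
\]
and take Hermitian parts. The boundary term drops out, and \eqref{poissonmu} remains.
\end{proof}

Changing variables from $\mu$ to $\zeta$ gives \eqref{poissonintro}. To bound $\Psi$, define, with $\kappa$ as in \eqref{kappa},
\[
\mathcal M(t)=\sup_{\zeta\in\R^2}\frac1{2\pi}\int_{|\zeta'-\zeta|\le2|t|}\log\frac{4|t|}{|\zeta-\zeta'|}\Big(\kappa+\frac{2|\Phi^\circ|}{|t|}\Big)(\zeta')\,d\zeta' .
\]

\begin{proposition}\label{bound}
We have $|\Psi^{\pm1}(t,x,\mu)|\le e^{\mathcal M(t)}$, and consequently
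\begin{equation}\label{domination}
|\Phi(t,\cdot)|\le e^{2\mathcal M(t)}\,U(|t|)\big(\kappa+|\Phi^\circ|/|t|\big).
\end{equation}
\end{proposition}

\begin{proof}
The unitary connection on $\DD$ with $(0,1)$-part \eqref{dbar} has $(1,0)$-part $\tilde\nabla_\mu=\nabla_\mu^\circ+itc_\mu\Phi^\circ$. By \eqref{identities}, its curvature $K=[\tilde\nabla_\mu,\partial_\mb+b]$ is
\begin{align*}
K&=\tfrac i2\mathcal JF_{12}^\circ-it\big(c_\mb\nabla^\circ_\mu+c_\mu\nabla^\circ_\mb\big)\Phi^\circ-2itc_{\mu\mb}\Phi^\circ\\
&=\tfrac i2\mathcal J\big(F_{12}^\circ-D_y^\circ\Phi^\circ+2\Phi^\circ/t\big).
\end{align*}
Let $s=\Psi v$ for a constant unit vector $v$. Then $s$ has no zeros, $(\partial_\mb+b)s=0$, and $|s|=1$ on $\partial\DD$. We have
\[
\partial_\mu|s|^2=\langle\tilde\nabla_\mu s,s\rangle,\qquad \partial_\mb\partial_\mu|s|^2=|\tilde\nabla_\mu s|^2-\langle Ks,s\rangle .
\]
By the Cauchy--Schwarz inequality,
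\[
\Delta\log|s|\ge-2|K|\ge-\mathcal J\big(\kappa+2|\Phi^\circ|/|t|\big).
\]
The Green function of $\DD$ satisfies
\[
\frac1{2\pi}\log\Big|\frac{1-\mb'\mu}{\mu-\mu'}\Big|\le\frac1{2\pi}\log\frac{4|t|}{|\zeta-\zeta'|}.
\]
The maximum principle and the change of variables $\mu'\mapsto\zeta'$ now give $\log|s|\le\mathcal M(t)$. The same argument applies to the dual bundle, which has curvature $-K^T$ and holomorphic frame $(\Psi^{-1})^T$. This bounds $\Psi^{-1}$. Inequality \eqref{domination} then follows from \eqref{poissonmu}.
\end{proof}

\subsection{Growth of solutions}

\begin{proof}[Proof of Theorem \ref{maingrowth}]
The function $\log(4|t|/|\cdot|)$ has $L^2$-norm $C|t|$ on the disk of radius $2|t|$. So $\Phi^\circ$ contributes at most $C\|\Phi^\circ\|_{L^2}$ to $\mathcal M(t)$. For $|t|\le1$, the contribution of $\kappa$ is at most $C\|\kappa\|_{L^\infty}$. For $|t|\ge1$ we use $\log(4|t|/r)\le\log(4|t|)+\log_+(1/r)$. Altogether,
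\begin{equation}\label{Mlog}
\mathcal M(t)\le\frac m{2\pi}\log(1+|t|)+C .
\end{equation}
We have $U(t)1=t$. If $f$ is bounded with compact support, then $|U(t)f|\le Ct^{-1/2}$ for $t\ge1$, since the kernel is at most $t^{-1/2}(t-|\zeta-x|)^{-1/2}$. Part (i) now follows from \eqref{domination}.

For (ii) we use the following estimate. If $w\in C^\infty(\DD,\C^{n\times n})$ is skew-Hermitian on $\partial\DD$ and $w(1)=0$, then
\begin{equation}\label{schwarz}
\sup|w|\le C\sup|\partial_\mb w| .
\end{equation}
Indeed, the Cauchy transform of $\partial_\mb w$ is bounded in $C^{1/2}$ by the right hand side. Subtracting it from $w$ leaves a holomorphic function whose Hermitian part on $\partial\DD$ obeys the same bound. By Privalov's theorem this function is bounded in $C^{1/2}$ up to an additive constant, and the constant is fixed by $w(1)=0$.

Call a function \emph{moderate} if it is bounded by a polynomial in $|t|$, uniformly in $(x,\mu)$. All $(t,x)$-derivatives of $b$ are moderate. By Proposition \ref{bound} and \eqref{Mlog}, so are $\Psi^{\pm1}$. Suppose that the $(t,x)$-derivatives of $\Psi^{\pm1}$ of order at most $k$ are moderate, and let $w_j=\Psi^{-1}\partial_j\Psi$ for $j=0,1,2$. Then
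\[
\partial_\mb w_j=-\Psi^{-1}(\partial_jb)\Psi,
\]
and every $(t,x)$-derivative of $w_j$ satisfies the hypotheses of \eqref{schwarz}. So the derivatives of $w_j$ of order at most $k$ are moderate. Since $\partial_j\Psi=\Psi w_j$ and $\partial_j\Psi^{-1}=-w_j\Psi^{-1}$, the same holds for the derivatives of $\Psi^{\pm1}$ of order $k+1$. Induction and \eqref{solution} complete the proof.
\end{proof}

\subsection{Well-posedness}
Write $u=(P,Q)$ and equip $\g\subset\un$ with the Hilbert--Schmidt inner product, so that $\langle[X,Y],Y\rangle=0$. Fix $T,R>0$. In the rest of the paper, constants may depend on $T$, $R$ and $n$.

\begin{lemma}\label{apriori}
Let $u$ be the solution of \eqref{PQ} with data $u^\circ\in C_c^\infty$, where $\|u^\circ\|_{H^1}\le R$. Then
\begin{equation}\label{L1Linf}
\int_{-T}^T\|Q(t)\|_{L^\infty}\,dt\le C .
\end{equation}
If $u'\in C([-T,T],H^1)$ is another solution, then for $|t|\le T$ and $k=1,2$,
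\begin{equation}\label{energy}
\|u(t)-u'(t)\|_{L^2}\le C\|u(0)-u'(0)\|_{L^2},\qquad \|u(t)\|_{H^k}\le C\|u^\circ\|_{H^k}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{wardgauge} we have $|Q|=2|\Phi|$, which is gauge invariant. Since $H^1\subset L^4\cap L^6$, the norms $\|\kappa\|_{L^2}$, $\|\Phi^\circ\|_{L^2}$ and $\|\Phi^\circ\|_{L^6}$ are bounded by $C$. The Cauchy--Schwarz inequality gives $\mathcal M(t)\le C$ for $|t|\le T$. H\"older's inequality gives
\[
\big\|U(t)|\Phi^\circ|\big\|_{L^\infty}\le Ct^{2/3}\|\Phi^\circ\|_{L^6}.
\]
The Strichartz estimate \cite{Str} states that $\|U(\cdot)f\|_{L^6([0,T]\times\R^2)}\le C\|f\|_{H^{-1/2}}$. Applying it to $(1-\Delta)^{1/4}\kappa$ and using $W^{1/2,6}\subset L^\infty$, we get
\[
\|U(\cdot)\kappa\|_{L^6([0,T],L^\infty)}\le C\|\kappa\|_{L^2}.
\]
Now \eqref{L1Linf} follows from \eqref{domination}.

Let $(\delta P,\delta Q)=u-u'$. Then $[P,Q]-[P',Q']=[\delta P,Q]+[P',\delta Q]$, and the last term is orthogonal to $\delta Q$. Hence
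\begin{equation}\label{difference}
\Big|\frac d{dt}\|u-u'\|_{L^2}^2\Big|=2\big|\langle[\delta P,Q],\delta Q\rangle_{L^2}\big|\le C\|Q\|_{L^\infty}\|u-u'\|_{L^2}^2 .
\end{equation}
Gr\"onwall's inequality gives the first bound in \eqref{energy}. The solution $u$ is compactly supported in $x$, so we may take for $u'$ either zero or a spatial translate of $u$. This gives the $H^1$ bound.

For the $H^2$ bound, differentiate \eqref{PQ} twice in $x$. The term containing the undifferentiated $P$ again drops out. The Gagliardo--Nirenberg inequalities
\[
\|\partial P\|_{L^4}^2\le C\|\partial P\|_{L^2}\|\partial^2P\|_{L^2},\qquad \|\partial Q\|_{L^4}^2\le C\|Q\|_{L^\infty}\|\partial^2Q\|_{L^2}
\]
then yield
\[
\Big|\frac d{dt}\|\partial^2u\|_{L^2}^2\Big|\le C\big(\|Q\|_{L^\infty}+\|u\|_{H^1}\big)\|\partial^2u\|_{L^2}^2 ,
\]
and we conclude by Gr\"onwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainH1}]
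By \eqref{energy} and density, the solution map extends to a map $S$ from $\{\|u^\circ\|_{H^1}<R\}$ to $C([-T,T],L^2)$ that is Lipschitz for the $L^2$-norm of the data. By lower semicontinuity, \eqref{L1Linf} and the $H^k$ bounds persist for $Su^\circ$. Approximating solutions are bounded in $H^1$, so they converge in $L^4$, and $Su^\circ$ solves \eqref{PQ}.

Continuity in $H^1$ follows from the usual nonlinear interpolation argument (cf.\ \cite{BS}). Let $\Pi_k$ be the projection onto the frequencies $|\xi|\le2^k$. For $k\ge1$ and $|t|\le T$,
\begin{align*}
2^k\|(\Pi_k-\Pi_{k-1})Su^\circ(t)\|_{L^2}&\le2^k\|Su^\circ(t)-S\Pi_ku^\circ(t)\|_{L^2}+C2^{-k}\|S\Pi_ku^\circ(t)\|_{H^2}\\
&\le C\gamma_k(u^\circ),
\end{align*}
where
\[
\gamma_k(u^\circ)=2^k\|(1-\Pi_k)u^\circ\|_{L^2}+2^{-k}\|\Pi_ku^\circ\|_{H^2}.
\]
Each $\gamma_k$ is a seminorm, and Young's inequality gives $\sum_k\gamma_k(u^\circ)^2\le C\|u^\circ\|_{H^1}^2$. So $u^\circ\mapsto(\gamma_k(u^\circ))_k$ is continuous from $H^1$ to $\ell^2$. It follows that
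\[
\|(1-\Pi_k)Su^\circ(t)\|_{H^1}\to0\qquad(k\to\infty),
\]
uniformly for $|t|\le T$ and for $u^\circ$ in compact subsets of the ball. Together with continuity in $L^2$, this shows that $S$ maps continuously into $C([-T,T],H^1)$.

Finally, \eqref{difference} holds for any two solutions in $C([-T,T],H^1)$ and involves the sup-norm of only one of them. Taking that one to be $Su^\circ$ proves uniqueness. As $T$ and $R$ were arbitrary, the proof is complete.
\end{proof}

\end{document}
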